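\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=24mm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\hd}{\dim_{\textup{H}}}
\newcommand{\bd}{\dim_{\textup{B}}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{H\"older maps onto cubes at the critical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A set can be mapped onto the cube $[0,1]^m$ by an $\alpha$-H\"older map only if it has positive $\alpha m$-dimensional Hausdorff measure. We prove the converse for all $0<\alpha<1$ and all $m$, for every Borel set in Euclidean space and every compact doubling metric space. More strongly, on such a compact space every probability measure satisfying Frostman's condition with exponent $\alpha m$ is carried exactly to Lebesgue measure by an $\alpha$-H\"older map. The case where the domain is a square and $m=3$ is Arnold's problem, which was solved only recently. The converse is known to fail for $\alpha=1$, and we show that it fails for general compact metric spaces. As applications we obtain H\"older bijections from arbitrary finite sets of lattice points onto grids, a subpolynomial bound in Feige's grid problem, and a form of the dimension profile bound for H\"older images that is sharp up to a constant at every scale. We evaluate this bound for elliptical polynomial spirals.
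\end{abstract}

\maketitle

\section{Introduction}

A map $f:X\to Y$ between metric spaces is $\alpha$-H\"older with constant $c$ if
\[
d(f(x),f(y))\le c\,d(x,y)^\alpha \qquad (x,y\in X).
\]
Given $X$ and $Y$, one would like to know for which $\alpha$ such a map can be surjective. The standard obstruction is that $f$ multiplies dimension by at most $1/\alpha$, so that
\begin{equation}\label{dimbound}
\alpha\le \frac{\dim X}{\dim Y}
\end{equation}
for the Hausdorff and box dimensions. Burrell, Falconer and Fraser \cite{BFF} refined this obstruction in their study of the elliptical polynomial spirals
\[
S_{p,q}=\{t^{-p}\cos t+it^{-q}\sin t: 1<t<\infty\}\qquad (0<p\le q).
\]
They replaced $\dim X$ by a dimension profile, which they estimated by using fractional Brownian motion as a nearly extremal H\"older map. When the target is a spiral, bounds of this kind are in general not sharp \cite{Fr21,CV}. Fraser \cite[Section 17.10]{FrBook} asks, in the setting of homeomorphisms, when the sharp exponents do come from dimension theory. Any positive answer requires a way of constructing H\"older maps from size information alone.

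We give such a construction, with no loss, for surjections onto cubes. If $0<\alpha<1$, $m\in\N$ and $E\subset\R^n$ is a Borel set, we prove that
\begin{equation}\label{headline}
\text{there is an $\alpha$-H\"older map of $E$ onto $[0,1]^m$}\quad\Longleftrightarrow\quad \cH^{\alpha m}(E)>0.
\end{equation}
This follows from Theorem \ref{transport}, which characterises the measures that an $\alpha$-H\"older map can carry to Lebesgue measure on the cube.

The content of \eqref{headline} lies in the critical case $\hd E=\alpha m$. Keleti, M\'ath\'e and Zindulka \cite{KMZ} showed that $\hd E>\alpha m$ is sufficient, and Zindulka \cite{Zi} and Balka and Keleti \cite{BK} treated more general targets with an arbitrarily small loss in the exponent. These arguments pass to a large ultrametric subset, and they reach the critical exponent for ultrametric and, more generally, monotone spaces \cite{KMZ}. Outside that class even the simplest case was open for a long time. In 1988 Arnold \cite[Problem 1988--5]{Ar} asked whether there is a $2/3$-H\"older map from the square onto the cube. Stong \cite{St} solved the analogous problem for lattices, and Shchepin \cite{Sh10} obtained every smaller exponent. In 2026 Badger and Palmer \cite{BP} and Shchepin \cite{Sh26} independently constructed $n/m$-H\"older maps from $[0,1]^n$ onto $[0,1]^m$. Their maps are built from linear images of products of particular self-similar curves, and so depend on the product structure of the domain.

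The Lipschitz case $\alpha=1$ behaves differently. Vitushkin, Ivanov and Melnikov \cite{VIM} disproved a conjecture of Kolmogorov by finding a compact planar set of positive length that no Lipschitz function maps onto a segment. On the other hand, G\'asp\'ar \cite{Ga} has recently proved \eqref{headline} for $\alpha=1$ and $m=n$, solving a problem of Laczkovich. Our result says that the phenomenon of \cite{VIM} occurs for no exponent below $1$.

Like fractional Brownian motion, our maps are built from random perturbations at every scale. At the critical exponent each scale contributes an error of the same size, and so a purely random construction loses a logarithm. We instead correct the error at each scale before passing to the next. We first find a random Lipschitz self-map of the cube that removes the current error exactly on average. We then apply independent copies of it to small pieces of the domain, and use the rounding method of Beck and Fiala \cite{BF} to choose an outcome that is close to the average everywhere.

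Several other ingredients are adapted from earlier work. Averaging over the centre of a collapsing map comes from the deformation theorem of Federer and Fleming \cite{FF}. Laczkovich \cite{La} used Hall's theorem to turn discrepancy estimates into bounded displacements. Densities are corrected scale by scale in the work of Rivi\`ere and Ye \cite{RY} and McMullen \cite{Mc} on the prescribed Jacobian equation. Widely separated scales and cut-offs at random radii are familiar from embeddings of snowflaked metric spaces \cite{As,NN}.

\section{Statement and Discussion of results}

We first state the mapping theorems for measures and sets. We then apply them to regular sets, to finite sets of lattice points and to dimension profiles.

\subsection{Measures and sets}
Throughout, $Q=[0,1]^m$ carries the maximum norm $\|\cdot\|$ and Lebesgue measure $\cL$. For $0<a\le1$, let $\cP_a$ be the set of probability measures $h\cL$ on $Q$ with $a\le h\le 1/a$. The image of a measure $\mu$ under $f$ is written $f\mu$. We write $W(\sigma,\nu)\le\rho$ if the probability measures $\sigma$ and $\nu$ have a coupling concentrated on $\{(y,y'):\|y-y'\|\le\rho\}$.

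For $D\in\N$, we say that a metric space $X$ has \emph{Nagata constant} $D$ if, for every $r>0$, it is covered by $D$ families of sets of diameter at most $Dr$ such that distinct members of the same family are at distance at least $r$. A space has such a constant precisely when it has finite Nagata dimension, and this is true of all doubling spaces \cite{LS}. For subsets of $\R^n$ one may take $D=2^n$, by sorting the cubes of a grid according to parity.

An \emph{$\alpha$-modulus} is an increasing homeomorphism $\omega$ of $[0,\infty)$ such that $\omega(r)/r^\alpha$ is non-increasing. The main example is $\omega(r)=cr^\alpha$.

\begin{theorem}\label{transport}
Let $m,D\in\N$ and $0<a\le1$. There is a constant $C_0=C_0(m,D,a)$ with the following property. Let $0<\alpha<1$, let $\omega$ be an $\alpha$-modulus and put $C=C_0^{1/(1-\alpha)}$. Let $\mu$ be a Borel probability measure on a compact metric space $X$ with Nagata constant $D$, and let $\nu\in\cP_a$.
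\begin{enumerate}
\item[(i)] Suppose that
\begin{equation}\label{frost}
\mu(B(x,r))\le\omega(r)^m
\end{equation}
for all $x\in X$ and $r>0$. Then there is a surjection $f:X\to Q$ such that $f\mu=\nu$ and
\begin{equation}\label{modulus}
\|f(x)-f(y)\|\le C\,\omega(d(x,y))\qquad(x,y\in X).
\end{equation}
\item[(ii)] Suppose that \eqref{frost} holds for all $x\in X$ and $r\ge\delta$, where $\delta>0$. Then there is a map $f:X\to Q$ satisfying \eqref{modulus} and $W(f\mu,\nu)\le C\omega(\delta)$.
\end{enumerate}
\end{theorem}

Up to a constant, the hypothesis of (i) is also necessary. Indeed, if $f\mu=\nu$ and \eqref{modulus} holds, then $\mu(B(x,r))\le\nu(B(f(x),C\omega(r)))\le a^{-1}(2C\omega(r))^m$.

For sets, the relevant quantity is the Hausdorff content
\[
\cH^{\omega^m}_\infty(X)=\inf\Big\{\sum_i\omega(|U_i|)^m: X\subset\bigcup_iU_i\Big\},
\]
where $|U|$ is the diameter of $U$. It determines the volume of the largest cube that $X$ can fill.

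\begin{theorem}\label{sets}
Let $0<\alpha<1$, let $\omega$ be an $\alpha$-modulus and let $X$ be a non-empty compact metric space with Nagata constant $D$. Let $\ell_*$ be the supremum of those $\ell\ge0$ for which some surjection $f:X\to[0,\ell]^m$ satisfies $\|f(x)-f(y)\|\le\omega(d(x,y))$ for all $x,y$. Then
\[
c\,\cH^{\omega^m}_\infty(X)\le\ell_*^m\le\cH^{\omega^m}_\infty(X),
\]
where $c>0$ depends only on $m$, $D$ and $\alpha$.
\end{theorem}

\begin{proof}
Write $H=\cH^{\omega^m}_\infty(X)$. The upper bound holds because $f(U)$ lies in a cube of side $\omega(|U|)$. For the lower bound, assume $H>0$. Since $\omega(r)/r$ is non-increasing, $\omega$ is subadditive and $\omega\circ d$ is a metric. Frostman's lemma \eqref{frostman1} for this metric gives a probability measure with $\mu(B(x,r))\le c_m\omega(r)^m/H$. Apply Theorem \ref{transport}(i) with $\nu=\cL$ and the modulus $(c_m/H)^{1/m}\omega$, and multiply the resulting map by $\ell=C^{-1}(H/c_m)^{1/m}$.
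\end{proof}

The equivalence \eqref{headline} is the case $Y=Q$, $\beta=1$ of the next statement.

\begin{corollary}\label{borel}
Let $0<\alpha<\beta\le1$ and $t=m/\beta$. Suppose that the metric space $Y$ is a $\beta$-H\"older image of $Q$ and that $\cH^t(Y)>0$. Then a Borel set $E\subset\R^n$ can be mapped onto $Y$ by an $\alpha$-H\"older map if and only if $\cH^{\alpha t}(E)>0$.
\end{corollary}

\begin{proof}
Necessity is the usual distortion estimate for Hausdorff measures. If $\cH^{\alpha t}(E)>0$, then $E$ has a compact subset of positive $\cH^{\alpha t}$ measure \cite[Chapter 8]{Ma}, and hence of positive content. As $\alpha t=(\alpha/\beta)m$, Theorem \ref{sets} gives an $(\alpha/\beta)$-H\"older map from this subset onto $Q$. Extend each coordinate to $E$ by McShane's theorem, truncate it to $[0,1]$, and compose with the map from $Q$ onto $Y$.
\end{proof}

For example, $Y$ may be any closed connected Riemannian $m$-manifold, with $\beta=1$. By a theorem of Remes (see \cite{BV}), it may also be any non-trivial connected self-similar set with the open set condition, with $m=1$ and $t=\hd Y$.

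Neither of the two main hypotheses of Theorems \ref{transport} and \ref{sets} can be removed. For $\alpha=1$, both theorems fail by \cite{VIM}. Theorem \ref{transport} then fails even for $X=Q$ and $\mu\in\cP_a$ when $m\ge2$, by work of Dymond, Kalu\v{z}a and Kopeck\'a \cite{DKK}. Some restriction on the geometry of $X$ is needed as well.

\begin{theorem}\label{counter}
Let $0<\alpha\le1$ and $m\in\N$. There is a compact metric space $X$ with $\cH^{\alpha m}(X)>0$ such that every $\alpha$-H\"older image of $X$ in $\R^m$ has Lebesgue measure zero.
\end{theorem}

The example is a product of Hamming cubes. An unpublished abstract example for $\alpha=m=1$, due to Konyagin, is mentioned in \cite{KMZ}.

Theorem \ref{transport} is proved by iterating the following lemma. It improves the accuracy of an approximate solution by any factor $M$, while multiplying the old Lipschitz constant by a factor $L$ that does not depend on $M$.

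\begin{lemma}\label{step}
There are $L\in\N$ and $A\ge1$, depending only on $m$, $D$ and $a$, with the following property. Let $X$, $\mu$ and $\nu$ be as in Theorem \ref{transport}, and let $M\ge2$ and $1/\rho\ge1$ be integers. Suppose that $f:X\to Q$ is Lipschitz with $W(f\mu,\nu)\le\rho$, and that $r>0$ satisfies
\begin{equation}\label{small}
\mu(B(x,r))\le\Big(\frac{\rho}{AM^2}\Big)^m\qquad(x\in X).
\end{equation}
Then there is a map $F:X\to Q$ such that
\begin{equation}\label{stepout}
W(F\mu,\nu)\le\frac{\rho}{M},\qquad \sup_X\|F-f\|\le L\rho,\qquad \Lip F\le L\Lip f+AM^{2m}\frac{\rho}{r}.
\end{equation}
\end{lemma}

\subsection{Applications}
A compact metric space $X$ is \emph{Ahlfors $s$-regular}, where $s>0$, if $|X|>0$ and $\cH^s(B(x,r))$ is comparable to $r^s$ for all $x\in X$ and $0<r\le|X|$. The analogue of Arnold's problem has a positive answer for every such space.

\begin{corollary}\label{regular}
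Let $X$ be a compact Ahlfors $s$-regular space and let $m>s$ be an integer. There is an $(s/m)$-H\"older surjection $f:X\to Q$ that carries normalised $\cH^s$ to $\cL$ and has fibres of bounded cardinality. Moreover,
\[
\dim f(E)=\frac ms\dim E\qquad\text{for every }E\subset X,
\]
where $\dim$ is the Hausdorff, lower box or upper box dimension.
\end{corollary}

\begin{proof}
Regular spaces are doubling, so Theorem \ref{transport}(i) gives an $(s/m)$-H\"older surjection with $f\mu=\cL$, where $\mu$ is normalised $\cH^s$. Let $V\subset Q$ have diameter at most $\rho$, where $0<\rho\le1$, and put $r=\rho^{m/s}$. Suppose that $x_1,\dots,x_K\in f^{-1}(V)$ are more than $r$ apart. The balls $B(x_i,r/2)$ are disjoint and are mapped into a cube of side $O(\rho)$, so $Kr^s=O(\rho^m)=O(r^s)$. Thus $f^{-1}(V)$ is covered by a bounded number of balls of radius $\rho^{m/s}$. Letting $\rho\to0$ bounds the fibres. Pulling back covers of $f(E)$ gives $\dim E\le(s/m)\dim f(E)$, and the H\"older condition gives the reverse inequality.
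\end{proof}

Taking $X=[0,1]^n$ recovers the existence theorem of \cite{BP,Sh26}, though not their explicit maps. One may equally take the Sierpi\'nski carpet, the Menger sponge or a Carnot--Carath\'eodory ball in the Heisenberg group.

Next we consider finite sets. Stong \cite{St} found an $(n/m)$-H\"older bijection from $\Z^n$ onto $\Z^m$. Feige asked whether every set of $k^2$ points in $\Z^2$ can be mapped bijectively onto the $k\times k$ grid with a Lipschitz constant independent of $k$. The answer is negative in every dimension $n\ge2$ \cite{DKK}, which leaves the problem of how fast the best constant grows. Dymond \cite{Dy} proved a logarithmic upper bound for random sets. For arbitrary sets the trivial bound is of order $k$, and we know of no earlier subpolynomial one.

\begin{corollary}\label{lattice}
Let $m\ge n\ge1$ and $k\ge3$, and let $S\subset\Z^n$ have exactly $k^m$ points. There is a bijection $G:S\to\{1,\dots,k\}^m$ such that, for all $x,y\in S$,
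\[
\|G(x)-G(y)\|\le\begin{cases}c\,|x-y|^{n/m}&\text{if }m>n,\\ e^{c\sqrt{\log k}}\,|x-y|&\text{if }m=n,\end{cases}
\]
where $c$ depends only on $m$ and $n$.
\end{corollary}

\begin{proof}
Normalised counting measure $\mu$ on $S$ satisfies $\mu(B(x,r))\le\min\{1,(3r)^nk^{-m}\}$ for $r\ge1$. If $m>n$, put $\alpha=n/m$ and $\omega(r)=(3r)^\alpha/k$. If $m=n$, put $\alpha=1-(\log k)^{-1/2}$ and $\omega(r)=(3r/k)^\alpha$. In both cases Theorem \ref{transport}(ii) applies with $\delta=1$ and $\nu=\cL$, and gives a map $f$.

The coupling of $f\mu$ and $\cL$ yields a doubly stochastic matrix indexed by the points of $S$ and the $k^m$ grid cubes of side $1/k$ in $Q$. Its $(x,R)$ entry vanishes unless $\dist(f(x),R)\le C\omega(1)$. By Birkhoff's theorem its support contains a permutation. Hence there is a bijection $G$ with $\|G(x)-kf(x)\|\le Ck\omega(1)+1$, and for $x\ne y$ we get
\[
\|G(x)-G(y)\|\le3Ck\,\omega(|x-y|)+2.
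\]
This proves the first bound. When $m=n$, the right-hand side is at most $(9C_0^{1/(1-\alpha)}k^{1-\alpha}+2)|x-y|$, which proves the second.
\end{proof}

We now return to the method of \cite{BFF}. For bounded $E\subset\R^n$ and $s,\delta>0$, define
\[
\cM^s_\delta(E)=\inf\Big\{\sum_i\max\{1,|U_i|/\delta\}^s:E\subset\bigcup_iU_i\Big\}.
\]
The box dimension profiles $\bd^sE$ of \cite{Fa} are the lower and upper growth exponents of this quantity as $\delta\to0$; see Section \ref{frostsec}. Index-$\alpha$ fractional Brownian motion into $\R^m$ realises the profile with $s=\alpha m$ at the level of exponents \cite{Fa,Bu}. The next result realises it up to a constant at each scale, by maps that are exactly $\alpha$-H\"older. We write $N_\rho$ for the least number of cubes of side $\rho$ needed to cover a set.

\begin{theorem}\label{boxes}
Let $0<\alpha<1$ and $\delta>0$, and let $E\subset\R^n$ be non-empty and bounded. Then
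\[
c\,\cM^{\alpha m}_\delta(E)\le\sup_fN_{\delta^\alpha}(f(E))\le2^m\cM^{\alpha m}_\delta(E),
\]
where the supremum is over all $\alpha$-H\"older maps $f:E\to\R^m$ with constant $1$, and $c>0$ depends only on $n$, $m$ and $\alpha$.
\end{theorem}

\begin{proof}
Neither quantity changes on passing to the closure, so assume that $E$ is compact. The upper bound follows from $N_{\delta^\alpha}(f(U))\le2^m\max\{1,|U|/\delta\}^{\alpha m}$. For the lower bound, apply Theorem \ref{transport}(ii) to the measure in \eqref{frostman2}, with $s=\alpha m$, $\nu=\cL$ and
\[
\omega(r)=\big(c_{n,s}/\cM^{s}_\delta(E)\big)^{1/m}(r/\delta)^\alpha.
\]
Multiply the resulting map by $\ell=\delta^\alpha/(C\omega(\delta))$. The new map has H\"older constant $1$, and its image comes within $\delta^\alpha$ of every point of $[0,\ell]^m$. Covering this image therefore takes at least $(\ell/(3\delta^\alpha))^m=(3C\omega(\delta))^{-m}$ cubes of side $\delta^\alpha$, as required.
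\end{proof}

For the elliptical polynomial spirals this quantity can be found explicitly.

\begin{theorem}\label{spiral}
Let $0<p<1$, $q\ge p$ and $1<s<2$. Then
\[
\bd^sS_{p,q}=\Delta:=1+\frac{(1-p)(s-1)}{1+q(s-1)},
\]
and $\cM^s_\delta(S_{p,q})$ is comparable to $\delta^{-\Delta}$ for $0<\delta<1$. In particular, if $s=2\alpha$, then the largest value of $N_\rho(f(S_{p,q}))$ over $\alpha$-H\"older maps $f:S_{p,q}\to\R^2$ with constant $1$ is comparable to $\rho^{-\Delta/\alpha}$ for $0<\rho<1$.
\end{theorem}

When $p=q$, this shows that the case $\theta=1$ of the upper bound in \cite[Lemma 2.10]{BFF} is exact. When $p<q$, it corrects that bound, in which the denominator $1+q(s-1)$ is increased by $(1-\alpha)(q-p)$. The discrepancy comes from the proof of \cite[Lemma 2.2]{BFF}, where the image of a $u\times v$ rectangle is placed inside a rectangle with sides of order $u^\alpha$ and $v^\alpha$. This is not possible for general H\"older maps. It is possible for the identity, so the dimension formulae of \cite{BFF} are unaffected.

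\section{Preliminaries}

This section fixes notation and collects the standard tools used in the proofs.

\subsection{Notation, couplings and random maps}
Balls are closed. We write $x\lesssim y$ if $x\le cy$ for a constant $c$ depending only on the fixed parameters of the statement being proved, and $x\approx y$ if $x\lesssim y\lesssim x$. When $1/\rho\in\N$, we let $\cG_\rho$ be the partition of $Q$ into half-open grid cubes of side $\rho$, with the upper faces of $Q$ added to the adjacent cubes.

We use three facts about $W$. First, it satisfies the triangle inequality, by gluing couplings. Second, if $W(\sigma,\nu)\le\rho$, then the $\sigma$-measure of a Borel set is at most the $\nu$-measure of its closed $\rho$-neighbourhood, and vice versa. The third is a partial converse. For $\cS\subset\cG_\rho$, let $\partial\cS$ be the set of cubes in $\cG_\rho\setminus\cS$ that share a face with a member of $\cS$. Then
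\begin{equation}\label{hall}
\sum_{P\in\cS}\sigma(P)\le\sum_{P\in\cS\cup\partial\cS}\nu(P)\ \text{ for all }\cS\subset\cG_\rho\quad\Longrightarrow\quad W(\sigma,\nu)\le2\rho.
\end{equation}
Indeed, the weighted form of Hall's marriage theorem gives a coupling that moves mass only between equal or adjacent cubes.

A \emph{random map} is a Borel random element $\Psi$ of the space of continuous maps $Q\to Q$. It \emph{carries $\sigma$ to $\nu$ on average} if $\E\,\sigma(\Psi^{-1}V)=\nu(V)$ for all Borel sets $V$. If $\Psi$ carries $\sigma$ to $\sigma'$ on average, and an independent $\Psi'$ carries $\sigma'$ to $\sigma''$ on average, then $\Psi'\circ\Psi$ carries $\sigma$ to $\sigma''$ on average, by Fubini's theorem.

\subsection{Frostman measures and dimension profiles}\label{frostsec}
If $X$ is a compact metric space with $\cH^s_\infty(X)>0$, then there is a Borel probability measure $\mu$ on $X$ with
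\begin{equation}\label{frostman1}
\mu(B(x,r))\le c_s\,r^s/\cH^s_\infty(X)\qquad(x\in X,\ r>0);
\end{equation}
see \cite{Ho} or \cite[8.16--8.17]{Ma}. Similarly, a non-empty compact set $E\subset\R^n$ supports a probability measure $\mu$ with
\begin{equation}\label{frostman2}
\mu(B(x,r))\le c_{n,s}\,(r/\delta)^s/\cM^s_\delta(E)\qquad(x\in E,\ r\ge\delta).
\end{equation}
This is the finite stage of the usual proof \cite[Theorem 8.8]{Ma}. Place a unit mass at a point of $E$ in each cube of the $\delta$-grid that meets $E$. For $j=1,2,\dots$, scale down the mass in each cube of the $2^j\delta$-grid where necessary, so that it is at most $2^{js}$. The maximal cubes for which equality holds cover $E$, so the total mass is $\gtrsim\cM^s_\delta(E)$, and we normalise.

Falconer \cite{Fa} defines the capacity $C^s_\delta(E)$ by
\[
C^s_\delta(E)^{-1}=\inf_\mu\iint\min\{1,(\delta/|x-y|)^s\}\,d\mu(x)\,d\mu(y),
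\]
where $\mu$ ranges over probability measures on the closure of $E$. The lower and upper box dimension profiles are the lower and upper limits of $\log C^s_\delta(E)/\log(1/\delta)$ as $\delta\to0$, and $\bd^sE$ denotes their common value if they agree. For small $\delta$,
\begin{equation}\label{cap}
\cM^s_\delta(E)/\log(1/\delta)\lesssim C^s_\delta(E)\le\cM^s_\delta(E).
\end{equation}
The first inequality follows on summing \eqref{frostman2} over dyadic annuli. For the second, let $\{U_i\}$ be a disjoint Borel cover and put $w_i=\max\{1,|U_i|/\delta\}^s$. The double integral is at least $\sum_i\mu(U_i)^2/w_i$, which is at least $1/\sum_iw_i$ by the Cauchy--Schwarz inequality. See also \cite{Zh} for recent work relating box profiles to intermediate dimensions.

\subsection{A rounding lemma}
The following is a standard variant of the Beck--Fiala theorem \cite{BF}. What matters for us is that the bound depends on neither the number of vectors nor the number of coordinates.

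\begin{lemma}\label{round}
Let $\gamma>0$, and let $V_1,\dots,V_K$ be random vectors in $\R^J$ all of whose values have $\ell^1$ norm at most $\gamma$. Then one can choose a value $v_i$ of each $V_i$ so that every coordinate of $\sum_i(v_i-\E V_i)$ has modulus at most $2\gamma$.
\end{lemma}

\begin{proof}
In finite dimensions the mean of a bounded random vector lies in the convex hull of its range. So $\E V_i=\sum_lp_{il}v_{il}$, a finite convex combination of values of $V_i$. We modify the weights $p_{il}$ until all are $0$ or $1$.

Call a weight \emph{floating} if it lies in $(0,1)$, and suppose that there are $w>0$ floating weights. An index $i$ with one floating weight has at least two, so there are at most $w/2$ such indices. Call a coordinate $j$ \emph{heavy} if the sum of $|v_{il}(j)|$ over the floating weights exceeds $2\gamma$. There are fewer than $w/2$ heavy coordinates. Preserving each sum $\sum_lp_{il}$ and each heavy coordinate of $\sum_{i,l}p_{il}v_{il}$ therefore imposes fewer than $w$ linear conditions on the floating weights. Move these weights along a line on which the conditions hold until one of them reaches $0$ or $1$, and repeat.

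At the end, exactly one weight equals $1$ for each $i$, and this selects $v_i$. A coordinate of $\sum p_{il}v_{il}$ does not change while it is heavy. Once it is not heavy, only the weights then floating can change, each by less than $1$ in total. So it changes by at most $2\gamma$.
\end{proof}

\section{Proofs}

\subsection{Proof of Lemma \ref{step}}
We begin with two lemmas about the cube alone. They show that the transport problem has Lipschitz solutions if it only has to be solved on average.

\begin{lemma}\label{box}
Let $0<b\le1$ and $g\cL,h\cL\in\cP_b$. There is a random map that is $L_0$-Lipschitz, fixes $\partial Q$ pointwise and carries $g\cL$ to $h\cL$ on average, where $L_0\ge1$ depends only on $m$ and $b$.
\end{lemma}

\begin{proof}
Let $0<\varepsilon<1/4$. For $y,z\in Q$ put
\[
\chi(y)=\min\{1,\dist(y,\partial Q)/\varepsilon\},\qquad\Psi_z(y)=(1-\chi(y))y+\chi(y)z.
\]
Each $\Psi_z$ maps $Q$ into $Q$, fixes $\partial Q$ and is $(1+1/\varepsilon)$-Lipschitz. We shall choose the law of $z$. For $\zeta\in L^\infty(Q)$, let $T\zeta$ be the image of the signed measure $g(y)\zeta(z)\,dy\,dz$ under $(y,z)\mapsto\Psi_z(y)$. We split it into three parts according to the value of $\chi(y)$, noting that the set $\{\chi<1\}$ has $g\cL$-measure at most $2m\varepsilon/b$.

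The region $\chi=1$ contributes the density $\kappa\zeta$, where $\kappa=\int_{\{\chi=1\}}g$ and $0\le1-\kappa\le2m\varepsilon/b$.

If $1/4<\chi(y)<1$, then $z\mapsto\Psi_z(y)$ is a homothety of ratio greater than $1/4$. On integrating in $y$, we see that this region contributes a density of modulus at most $4^m(2m\varepsilon/b)\|\zeta\|_\infty$.

Divide the region $\chi\le1/4$ into $2m$ pieces according to the nearest face of $Q$. By symmetry it suffices to consider the piece where $\chi(y)=y_1/\varepsilon$, so that $y_1\le\varepsilon/4$. This time fix $z$. The first coordinate of $\Psi_z(y)$ is $y_1+y_1(z_1-y_1)/\varepsilon$, a function of $y_1$ with derivative at least $1/2+z_1/\varepsilon$. For fixed $y_1$, the other coordinates undergo a homothety of ratio at least $3/4$. So $\Psi_z$ is injective on this piece, with Jacobian at least $(3/4)^{m-1}(1/2+z_1/\varepsilon)$. On integrating in $z$, we see that the piece contributes a density of modulus at most
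\[
\frac{(4/3)^{m-1}\|\zeta\|_\infty}{b}\int_0^1\frac{dz_1}{1/2+z_1/\varepsilon}=\frac{(4/3)^{m-1}\|\zeta\|_\infty}{b}\,\varepsilon\log(1+2/\varepsilon).
\]

Thus $T$ is a bounded linear operator on $L^\infty(Q)$, and $T-I$ has norm $\lesssim\varepsilon\log(1/\varepsilon)$. Fix $\varepsilon=\varepsilon(m,b)$ so that this norm is at most $b^2/2$. By the Neumann series $T$ is invertible, and $\zeta=T^{-1}h$ satisfies $\|\zeta-h\|_\infty\le b^2\|h\|_\infty\le b$. Hence $\zeta\ge0$. Also $\int\zeta=\int T\zeta=1$. Choosing $z$ at random with density $\zeta$ gives the required map $\Psi_z$.
\end{proof}

\begin{lemma}\label{average}
There is an integer $L=L(m,a)\ge1$ with the following property. Let $\nu\in\cP_a$ and $1/\rho\in\N$, and let $\sigma$ be a probability measure on $Q$ with $W(\sigma,\nu)\le\rho$. Then some random map is $L$-Lipschitz, moves each point by at most $L\rho$ and carries $\sigma$ to $\nu$ on average.
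\end{lemma}

\begin{proof}
We take $L\ge7$. If $\rho>1/7$, a constant map whose value has law $\nu$ will do. So assume $\rho\le1/7$, and write $\nu=h\cL$.

We first smooth $\sigma$. Let $\Phi:[-1,2]^m\to Q$ fold each coordinate by reflection in $0$ and $1$. Put $\Psi_0(y)=\Phi(y+v)$, where $v$ is uniform on $[-2\rho,2\rho]^m$. This map is $1$-Lipschitz and moves points by at most $2\rho$. For fixed $y$, the density of $\Psi_0(y)$ at $w\in Q$ is zero if $\|w-y\|>2\rho$, and otherwise lies between $(4\rho)^{-m}$ and $3^m(4\rho)^{-m}$. Moreover,
\[
a\rho^m\le\nu(B(w,\rho))\le\sigma(B(w,2\rho))\le\nu(B(w,3\rho))\le(6\rho)^m/a.
\]
Hence $\Psi_0$ carries $\sigma$ on average to a measure $g\cL\in\cP_{a'}$, where $a'=5^{-m}a$. By the triangle inequality, $W(g\cL,\nu)\le3\rho$.

Let $\pi$ be a coupling that witnesses this. For $R\in\cG_\rho$, let $g_R$ and $h_R$ be the densities of the two marginals of $\pi|_{R\times Q}$. These are non-negative and have equal integrals, and $\sum_Rg_R=g$ and $\sum_Rh_R=h$. Choose a closed cube $R^*\subset Q$ of side $7\rho$, aligned with the grid, that contains all points of $Q$ within $3\rho$ of $R$. Then $g_R$ and $h_R$ vanish outside $R^*$. Colour the cubes $R$ with $13^m$ colours according to their position in the grid modulo $13$. The cubes $R^*$ belonging to any one colour have disjoint interiors.

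Starting from the density $g$, run through the list of colours twice. At each step, add $\frac12(h_R-g_R)$ for every $R$ of the current colour. After $2\cdot13^m$ steps we arrive at $h$. Every density that occurs has the form
\[
\sum_R\big((1-t_R)g_R+t_Rh_R\big),
\]
where either all $t_R\in\{0,\frac12\}$ or all $t_R\in\{\frac12,1\}$. It is therefore at least $\frac12\min\{g,h\}\ge a'/2$ and at most $g+h\le2/a'$.

Two consecutive densities agree outside the cubes $R^*$ of the current colour, and have equal integrals over each of these cubes. After rescaling and normalising, Lemma \ref{box} applies in each such $R^*$ with $b=(a')^2/4$. Use the resulting random maps on these cubes and the identity elsewhere. The map so defined is continuous and is $L_0$-Lipschitz on each closed grid cube, so it is $L_0$-Lipschitz on the convex set $Q$. It moves points by at most $7\rho$, and it carries the one density to the next on average.

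Choose these $2\cdot13^m$ random maps independently of each other and of $\Psi_0$, and compose them with $\Psi_0$ in order. The composition has the required properties.
\end{proof}

We now prove Lemma \ref{step}. Let $L$ and $\Psi$ be given by Lemma \ref{average} with $\sigma=f\mu$. We regard $\Psi$ as taking its values in the compact set of $L$-Lipschitz maps $Q\to Q$ that move points by at most $L\rho$. Put
\begin{equation}\label{params}
\varepsilon_0=\frac{a}{(2M)^{2m}(2L+3)^{2m}},\qquad\eta=\frac{a\varepsilon_0}{2\cdot3^mD},\qquad\gamma=\frac{\varepsilon_0\rho^m}{4D},\qquad u=\frac{r}{6(D+1)}.
\end{equation}
Since $\varepsilon_0$ and $\eta$ are constant multiples of $M^{-2m}$, we may fix $A=A(m,D,a)\ge1$ so large that
\begin{equation}\label{Achoice}
\Big(\frac{\rho}{AM^2}\Big)^m\le\gamma\qquad\text{and}\qquad\frac{2DL\rho}{\eta u}\le AM^{2m}\frac\rho r.
\end{equation}

\medskip\noindent\textbf{Step 1: a random candidate for $F$.}
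Cover $X$ by families $\cU_1,\dots,\cU_D$ of non-empty sets of diameter at most $6Du$, with distinct members of each family at distance at least $6u$. The families are finite because $X$ is compact, and we treat members of different families as distinct. Let $U^+$ be the closed $2u$-neighbourhood of $U$. Within one family the sets $U^+$ are at distance at least $2u$ from each other. Each lies in a ball of radius $r$, so $\mu(U^+)\le\gamma$ by \eqref{small} and \eqref{Achoice}.

To each $U$ attach a pair $\xi_U=(\tau_U,\Psi_U)$, where $\tau_U$ is uniform on $[0,u]$, $\Psi_U$ is a copy of $\Psi$, and all these variables are independent. Define
\[
\psi_U(x)=\min\Big\{1,\max\Big\{0,\,1-\frac{\dist(x,U)-\tau_U}{\eta u}\Big\}\Big\}.
\]
This function equals $1$ on $U$, vanishes outside $U^+$ and is $1/(\eta u)$-Lipschitz. Set $F_0=f$. For $j=1,\dots,D$, put
\begin{equation}\label{glue}
F_j=(1-\psi_U)F_{j-1}+\psi_U\cdot(\Psi_U\circ f)\qquad\text{on }U^+,\ U\in\cU_j,
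\end{equation}
and $F_j=F_{j-1}$ elsewhere. Let $F=F_D$.

By convexity, each $F_j$ takes values in $Q$ and satisfies $\|F_j-f\|\le L\rho$. We claim that
\[
\Lip F_j\le L\Lip f+\frac{2jL\rho}{\eta u}.
\]
This is clear for $j=0$, so let $j\ge1$. If $d(x,y)\ge2u$, then $\|F_j(x)-F_j(y)\|\le(\Lip f+L\rho/u)\,d(x,y)$. If $d(x,y)<2u$, then $\{x,y\}$ meets at most one set $U^+$ with $U\in\cU_j$. Either $F_j=F_{j-1}$ at both points, or the formula \eqref{glue} holds at both points with the same $U$. Since $\|F_{j-1}-\Psi_U\circ f\|\le2L\rho$, in both cases
\[
\|F_j(x)-F_j(y)\|\le\Big(\max\{\Lip F_{j-1},L\Lip f\}+\frac{2L\rho}{\eta u}\Big)d(x,y).
\]
The claim follows by induction. By \eqref{Achoice}, the last two inequalities of \eqref{stepout} hold for every choice of the $\xi_U$.

Now fix $x\in X$. It lies in at most $D$ of the sets $U^+$, and for each of these the probability that $0<\psi_U(x)<1$ is at most $\eta$. So with probability at least $1-D\eta$ every $\psi_U(x)$ is $0$ or $1$. At least one of them equals $1$, because the sets $U$ cover $X$. On this event $F(x)=\Psi_U(f(x))$, where $U$ is the set with $\psi_U(x)=1$ from the last family that has one. Both the event and this set are determined by the radii $\tau_U$, which are independent of the maps $\Psi_U$. Therefore, for every Borel set $P\subset Q$,
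\begin{equation}\label{law}
\big|\mathbb P(F(x)\in P)-\mathbb P(\Psi(f(x))\in P)\big|\le D\eta.
\end{equation}

\medskip\noindent\textbf{Step 2: choosing an outcome.}
Let $\rho'=\rho/(2M)$. For $R\in\cG_\rho$ and $P\in\cG_{\rho'}$, put
\[
Z(R,P)=\mu\{x:f(x)\in R,\ F(x)\in P\}.
\]
We fix the variables $\xi_U$ one family at a time. Suppose that those of $\cU_1,\dots,\cU_{j-1}$ have been fixed, and average the vector $Z$ over those of $\cU_{j+1},\dots,\cU_D$. The value $F(x)$ depends on $\xi_U$ only if $x\in U^+$, and the sets $U^+$ with $U\in\cU_j$ are disjoint. The averaged vector therefore has the form
\[
V_0+\sum_{U\in\cU_j}V_U(\xi_U),
\]
where $V_U$ is the contribution of the points of $U^+$, and $V_0$ is constant. The entries of $V_U$ are non-negative and sum to $\mu(U^+)\le\gamma$. By Lemma \ref{round}, we can fix the variables of $\cU_j$ so that each entry differs from its mean by at most $2\gamma$. After $D$ rounds we have an outcome with $|Z(R,P)-\E Z(R,P)|\le2D\gamma$ for all $R$ and $P$.

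From now on $F$ and $Z$ refer to this outcome. Define
\[
e(R,P)=Z(R,P)-\int_{f^{-1}R}\mathbb P(\Psi(f(x))\in P)\,d\mu(x).
\]
Since $W(f\mu,\nu)\le\rho$, we have $\mu(f^{-1}R)\le(3\rho)^m/a$. Together with \eqref{law} and \eqref{params}, this gives
\begin{equation}\label{error}
|e(R,P)|\le2D\gamma+D\eta(3\rho)^m/a=\varepsilon_0\rho^m.
\end{equation}

\medskip\noindent\textbf{Step 3: Hall's condition.}
Let $\widehat R$ be the union of the cubes of $\cG_\rho$ whose grid position differs from that of $R$ by at most $L+1$ in each coordinate. It is a rectangular block. Both $F$ and $\Psi\circ f$ are within $L\rho$ of $f$, so $e(R,P)=0$ unless $P\subset\widehat R$. We also have
\[
\sum_Pe(R,P)=0\qquad\text{and}\qquad\sum_Re(R,P)=F\mu(P)-\nu(P),
\]
the latter because $\Psi$ carries $f\mu$ to $\nu$ on average.

Let $\cS\subset\cG_{\rho'}$. The sum $\sum_{P\in\cS}e(R,P)$ vanishes if $\cS$ contains all or none of the small cubes in $\widehat R$. In the remaining case $\widehat R$ contains a member of $\partial\cS$, because its small cubes are connected through their faces. Each small cube lies in at most $(2L+3)^m$ of the blocks $\widehat R$, and each block contains at most $(2M)^m(2L+3)^m$ small cubes. Hence, by \eqref{error},
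\[
\sum_{P\in\cS}\big(F\mu(P)-\nu(P)\big)\le(2M)^m(2L+3)^{2m}\varepsilon_0\rho^m\,\#\partial\cS=a(\rho')^m\,\#\partial\cS\le\sum_{P\in\partial\cS}\nu(P).
\]
By \eqref{hall}, $W(F\mu,\nu)\le2\rho'=\rho/M$. This proves Lemma \ref{step}.\qed

\subsection{Proof of Theorem \ref{transport}}
We treat (i) as the case $\delta=0$. Let $L$ and $A$ be as in Lemma \ref{step}, and put
\[
M=(2L)^{\lceil1/(1-\alpha)\rceil},\qquad\text{so that}\qquad M^{1/\alpha-1}\ge2L.
\]
This is where we use $\alpha<1$. For $k\ge0$, define $\rho_k$, $r_k$ and $\Lambda_k$ by
\[
\rho_k=M^{-k},\qquad\omega(r_k)=\frac{\rho_k}{AM^2},\qquad\Lambda_k=AM^{2m}\frac{\rho_k}{r_k}.
\]
Then $r_k$ decreases to $0$. As $\omega$ is an $\alpha$-modulus, $M=\omega(r_k)/\omega(r_{k+1})\le(r_k/r_{k+1})^\alpha$. Therefore
\begin{equation}\label{growth}
\Lambda_{k+1}\ge M^{1/\alpha-1}\Lambda_k\ge2L\Lambda_k.
\end{equation}

Let $f_0:X\to Q$ be constant, so that $W(f_0\mu,\nu)\le1=\rho_0$. If $r_k\ge\delta$ and $W(f_k\mu,\nu)\le\rho_k$, then \eqref{frost} allows us to apply Lemma \ref{step} with $\rho=\rho_k$ and $r=r_k$. This gives $f_{k+1}$ with $W(f_{k+1}\mu,\nu)\le\rho_{k+1}$. If $r_k<\delta$, put $f_{k+1}=f_k$. In both cases
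\[
\sup_X\|f_{k+1}-f_k\|\le L\rho_k\qquad\text{and}\qquad\Lip f_{k+1}\le L\Lip f_k+\Lambda_k.
\]
By \eqref{growth} and induction, $\Lip f_{k+1}\le2\Lambda_k$ for all $k\ge0$. The maps $f_k$ converge uniformly to a map $f:X\to Q$, and $\|f-f_{k+1}\|\le2L\rho_{k+1}\le L\rho_k$.

If $r_{k+1}<d(x,y)\le r_k$, then
\[
\|f(x)-f(y)\|\le2\Lambda_kr_k+2L\rho_k=2(AM^{2m}+L)\,AM^3\omega(r_{k+1})\le C'\omega(d(x,y)),
\]
where $C'=2A(A+L)M^{2m+3}$. If $d(x,y)>r_0$, then $\|f(x)-f(y)\|\le1=AM^2\omega(r_0)\le C'\omega(d(x,y))$. Since $M\le(2L)^{2/(1-\alpha)}$, we have $C'\le C_0^{1/(1-\alpha)}$ with $C_0=2A(A+L)(2L)^{4m+6}$. This proves \eqref{modulus}.

If $\delta=0$, then $f_k\mu$ converges weakly both to $f\mu$ and to $\nu$, so $f\mu=\nu$. The compact set $f(X)$ then has full Lebesgue measure in $Q$, and so equals $Q$. If $\delta>0$, let $k$ be the least index with $r_k<\delta$. Then $f=f_k$, and $W(f\mu,\nu)\le\rho_k=AM^2\omega(r_k)\le C\omega(\delta)$.\qed

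\subsection{Proof of Theorem \ref{counter}}
Let $s=\alpha m$, and choose integers $n_k\ge4$ with $n_k\to\infty$ and $e^{-n_k/8}\le n_k^{-s}$. Put $\ell_1=1$ and $\ell_{k+1}=2^{-n_k/s}\ell_k$, so that $\ell_{k+1}\le\ell_k/n_k$. Let $d_k$ be the Hamming distance on $\{0,1\}^{n_k}$ divided by $n_k$. Define
\[
X=\prod_{k\ge1}\{0,1\}^{n_k},\qquad d(x,y)=\max_k\ell_kd_k(x_k,y_k),
\]
and let $\mu$ be the uniform product measure on this compact space. Fixing $x_1,\dots,x_{k-1}$ defines a \emph{$k$-cylinder}. There are $\ell_k^{-s}$ of these, each of diameter $\ell_k$ and measure $\ell_k^s$, and they are at distance at least $\ell_k$ from each other.

Let $\ell_{k+1}\le r<\ell_k$ and $t=r/\ell_k$. Then $\mu(B(x,r))\le\ell_k^sb$, where $b$ is the proportion of $\{0,1\}^{n_k}$ that lies in a $d_k$-ball of radius $t$. If $t<1/n_k$, then $b=2^{-n_k}\le t^s$. If $1/n_k\le t\le1/4$, then Hoeffding's inequality gives $b\le e^{-n_k/8}\le t^s$. If $t>1/4$, then $b\le(4t)^s$. Thus $\mu(B(x,r))\le(4r)^s$ for all $r>0$, and $\cH^s(X)>0$.

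Now let $f:X\to\R^m$ be $\alpha$-H\"older, without loss of generality with constant $1$, and let $\varepsilon>0$. By concentration of measure in the Hamming cube \cite{Le}, there are numbers $\beta_k\to0$ such that the $\varepsilon$-neighbourhood of any set containing at least half of $\{0,1\}^{n_k}$ omits a proportion at most $\beta_k$. In a given $k$-cylinder, consider the points
\[
x^w=(x_1,\dots,x_{k-1},w,0,0,\dots)\qquad(w\in\{0,1\}^{n_k}),
\]
one from each of its $(k+1)$-cylinders. For each coordinate of $w\mapsto f(x^w)$, apply concentration to the two sets where it is at least, and at most, its median. We find that all but a proportion $2m\beta_k$ of the points $f(x^w)$ lie within $(\varepsilon\ell_k)^\alpha$ of a single point. The image of each $(k+1)$-cylinder has diameter at most $\ell_{k+1}^\alpha$. So the image of the $k$-cylinder has Lebesgue measure at most
\[
2^m\big((\varepsilon\ell_k)^\alpha+\ell_{k+1}^\alpha\big)^m+2m\beta_k2^{n_k}\ell_{k+1}^s=\ell_k^s\Big(2^m\big(\varepsilon^\alpha+2^{-n_k/m}\big)^m+2m\beta_k\Big).
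\]
Sum over the $k$-cylinders, let $k\to\infty$, and then let $\varepsilon\to0$. This shows that $f(X)$ has measure zero.\qed

\subsection{Proof of Theorem \ref{spiral}}
By \eqref{cap} and Theorem \ref{boxes}, it is enough to estimate $\cM^s_\delta(S_{p,q})$. Write $z(t)=(t^{-p}\cos t,t^{-q}\sin t)$, and for $0<\delta<1$ put
\[
K=\big\lceil\delta^{-(s-1)/(1+q(s-1))}\big\rceil.
\]
Then $K^{1+q(s-1)}\approx\delta^{1-s}$, $K^{1-p}/\delta\approx\delta^{-\Delta}$ and $K^{-q}\gtrsim\delta$.

The part of the spiral with $t\le K$ has length $\lesssim K^{1-p}$, so it is covered by $\lesssim K^{1-p}/\delta$ sets of diameter $\delta$. The rest lies in $[-K^{-p},K^{-p}]\times[-K^{-q},K^{-q}]$, which is covered by $\lesssim K^{q-p}$ squares of side $K^{-q}$. Hence
\[
\cM^s_\delta(S_{p,q})\lesssim K^{1-p}/\delta+K^{q-p}(K^{-q}/\delta)^s\approx\delta^{-\Delta}.
\]

For the lower bound, let $I_k=[2\pi k+\pi/4,2\pi k+3\pi/4]$ for $K\le k<2K$. Let $\lambda$ be the image under $z$ of the measure $\delta^{-1}K^{-p}\,dt$ on $\bigcup_kI_k$. Its total mass is $\approx\delta^{-\Delta}$. On each $I_k$ the first coordinate of $z$ is monotone, with derivative of modulus $\approx K^{-p}$. So each arc $z(I_k)$ gives mass $\lesssim|U|/\delta$ to a set $U$.

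To count the arcs that $U$ can meet, consider the norms $|(x,y)|_t=(t^{2p}x^2+t^{2q}y^2)^{1/2}$. If $t'>t>1$, then $|z(t')|_{t'}=1$ and $|z(t)|_{t'}\ge(t'/t)^p$, while $|\cdot|_{t'}\le(t')^q|\cdot|$. For $t\in I_k$ and $t'\in I_{k'}$ with $k<k'$, it follows that
\[
|z(t)-z(t')|\ge(t')^{-q}\big((t'/t)^p-1\big)\gtrsim(k'-k)K^{-1-q}.
\]
There are $K$ arcs in all, and $0<s-1<1$. The number of arcs meeting $U$ is therefore
\[
\lesssim1+K\min\{1,|U|K^q\}\le1+K(|U|K^q)^{s-1}\approx1+(|U|/\delta)^{s-1}.
\]
Thus $\lambda(U)\lesssim\max\{1,|U|/\delta\}^s$. Summing over any cover gives $\cM^s_\delta(S_{p,q})\gtrsim\delta^{-\Delta}$.\qed

\end{document}
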